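\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\NK}{{\mathcal N}_{\mathcal K}}
\newcommand{\ov}{\overline}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ze}{\zeta}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\numberwithin{equation}{section}

\title[Nearly analytic functions]{Nearly analytic functions and Szeg\H{o}'s theorem\\ in punctured Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a non-null function $f\in L^1(\T)$ has only finitely many negative frequencies, then $\log|f|$ is integrable. We study what is left of this when infinitely many are allowed. If they form a Hadamard lacunary sequence, then some positive power of $|\log|f||$ is still integrable; in particular, $f$ cannot vanish on a set of positive measure. On the other hand, every infinite set of negative frequencies, however sparse, admits a function for which no power greater than $1/2$ is integrable. It follows that the Szeg\H{o}--Kolmogorov completeness criterion survives the removal of a set of exponentials if and only if the set is finite, while a weaker form of it survives every lacunary removal. We also describe the extreme points of the unit ball in $H^\infty$ with lacunary spectral holes.
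\end{abstract}

\maketitle

\section{Introduction and results}

Let $\D$ be the open unit disk, $\T$ its boundary, and $m$ the normalized Lebesgue measure on $\T$. Integrals are taken over $\T$ against $m$ unless something else is indicated. For $f\in L^1=L^1(\T)$, we write $\operatorname{spec}f$ for the set of integers $n$ with $\widehat f(n)\ne0$. The Hardy space $H^p$, $1\le p\le\infty$, is formed by the $L^p$ functions with spectrum in $\Z_+=\{0,1,2,\dots\}$.

A non-null function $f\in H^1$ cannot be very small, in the sense that
\begin{equation}\label{eq:log}
\int\log|f|>-\infty.
\end{equation}
By duality, this is one half of the Szeg\H{o}--Kolmogorov theorem (see \cite[Chapter IV]{G}): given a {\it weight} $w$, that is, a nonnegative $L^1$ function, the system $\{z^n:n\in\Z_+\}$ is complete in $L^2(w)$ if and only if
\begin{equation}\label{eq:szego}
\int\log w=-\infty.
\end{equation}

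We want to know how these facts respond to a perturbation of $\Z_+$. Let $\K=\{k_1<k_2<\dots\}$ be a set of positive integers. The system
$$\mathcal E_\K:=\{z^n:\,n\in\Z_+\setminus\K\}$$
is associated with the {\it punctured Hardy spaces}
$$H^p_\K:=\{f\in H^p:\,\widehat f(k)=0\text{ for all }k\in\K\},$$
and every $L^1$ function that annihilates it belongs to the class
$$\NK:=\{f\in L^1:\,\operatorname{spec}f\subset\Z_+\cup(-\K)\}.$$
When $\K$ is thin, we think of the elements of $\NK$ as nearly analytic. If $\K$ is finite, a shift of the spectrum shows that \eqref{eq:log} holds for all non-null $f\in\NK$, and \eqref{eq:szego} remains the completeness criterion for $\mathcal E_\K$. The problem of how many exponentials may be removed without destroying completeness was raised by Olevskii and Ulanovskii \cite{OU}. Two basic questions arise here. Is there an infinite $\K$ that may be removed for {\it every} weight satisfying \eqref{eq:szego}? And what can be said when $\K$ is {\it lacunary}, meaning that
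\begin{equation}\label{eq:lac}
k_{j+1}\ge qk_j\quad\text{for some }q>1\text{ and all }j\,?
\end{equation}

Let us recall the neighboring results. When the {\it whole} spectrum of a non-null $f$ is lacunary, Zygmund's theorem \cite[Chapter V]{Z} says that $f\ne0$ a.e., and Nazarov \cite{N} proved that $\log|f|$ is then integrable to every power. When the coefficients $\widehat f(-n)$ decay at a suitable nearly exponential rate, \eqref{eq:log} is true by a theorem of Volberg; see \cite[Chapter VII]{K} for this and for Beurling's earlier uniqueness theorem. Neither situation covers $\NK$, where the analytic part is arbitrary and the remaining coefficients may decay slowly. Closer to us are the theorems of Douglas, Shapiro and Shields \cite{DSS} and of Aleksandrov \cite{A} on the absence of pseudocontinuations for lacunary power series. As far as we know, the two questions above have remained open, and so has the question whether a non-null $f\in\NK$ can vanish on a set of positive measure, for a general lacunary $\K$.

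Our main result reads as follows.

\begin{thm}\label{thm:main}
For each $q>1$ there is a number $\al=\al(q)\in(0,1)$ with the following property. If $\K$ satisfies \eqref{eq:lac} and $f\in\NK$ is non-null, then
$$\int\big|\log|f|\big|^\al<\infty.$$
In particular, $f\ne0$ a.e. on $\T$.
\end{thm}

\begin{exmp}
Let $W=\sum a_jz^{k_j}$ be a non-null lacunary series with $(a_j)\in\ell^2$. The theorem shows that $\ov W$ cannot agree with an $H^1$ function on a set of positive measure. For sets that contain an arc, this follows from Hadamard's gap theorem by analytic continuation.
\end{exmp}

\begin{exmp}
For $\K=\{2^j\}$, the uniqueness assertion has an elementary proof, for which we claim no novelty. Suppose $f\in\NK$ vanishes on a set of positive measure, and let $\omega=\exp(2\pi i/2^n)$. For large $n$, the function $f(\omega z)-f(z)$ also vanishes on such a set. It has finitely many negative frequencies, so it is null, and it follows that $f=0$. This argument depends on the divisibility properties of $\K$, of which \eqref{eq:lac} says nothing.
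\end{exmp}

One might expect that $\al=1$ will do, at least for very sparse $\K$. In fact, it never does.

\begin{thm}\label{thm:neg}
Let $\K$ be any infinite set of positive integers, and let $\psi:[0,\infty]\to[0,\infty]$ be nondecreasing, with $\psi(t)/\sqrt t\to\infty$ as $t\to\infty$. Then there is a non-null $f\in\NK\cap L^2$ such that $\widehat f(0)=0$ and
$$\int\psi\Big(\log^+\frac1{|f|}\Big)=\infty.$$
\end{thm}

Thus the power scale in Theorem \ref{thm:main} is the right one, and the critical exponent lies in $(0,1/2]$ for every infinite lacunary set. We do not determine its exact value. The two questions on completeness are now answered.

\begin{thm}\label{thm:szego}
Let $\K$ be a set of positive integers.
\par{\rm (a)} The system $\mathcal E_\K$ is complete in $L^2(w)$ for every weight $w$ satisfying \eqref{eq:szego} if and only if $\K$ is finite.
\par{\rm (b)} If $\K$ satisfies \eqref{eq:lac}, then $\mathcal E_\K$ is complete in $L^2(w)$ whenever $\int(\log^+(1/w))^{\al(q)}=\infty$. In particular, it is complete in $L^2(E)$ for every $E\subset\T$ with $m(E)<1$.
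\end{thm}

Our argument has a parallel in Dyakonov's description \cite{D1} of the extreme points of the unit ball in $H^1_\K$, with $\K$ finite. There, the conditions imposed at the holes are written as a linear system whose matrix consists of Fourier coefficients of an outer function, and the problem is decided by the rank of that matrix. We set up such a system for an outer function that compensates the size of $f$. The matrix is now infinite, but lacunarity makes it triangular, with a Hilbert--Schmidt off-diagonal part. This gives a quantitative substitute for the rank condition (Lemma \ref{lem:matrix}), which we then apply at many scales.

The method has something to say about extreme points too. De Leeuw and Rudin \cite{dLR} proved that a unit-norm function $f\in H^\infty$ is an extreme point of the unit ball if and only if
\begin{equation}\label{eq:dlr}
\int\log(1-|f|)=-\infty.
\end{equation}
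Dyakonov extended this to $H^\infty_\K$ with $\K$ finite \cite{D2}, and asked what happens when both $\K$ and its complement are infinite \cite{D3}. Unlike Szeg\H{o}'s criterion, this one tolerates lacunary holes.

\begin{thm}\label{thm:ext}
If $\K$ is lacunary, then a unit-norm function $f\in H^\infty_\K$ is an extreme point of the unit ball of $H^\infty_\K$ if and only if it satisfies \eqref{eq:dlr}.
\end{thm}

Section 2 contains three lemmas. Theorem \ref{thm:main} is proved in two steps: we obtain a local inequality in Section 3 and iterate it in Section 4. Theorem \ref{thm:neg} is proved in Section 5, and the remaining two theorems in Section 6.

\section{Preliminaries}

In Sections 2--4, the set $\K$ is infinite and satisfies \eqref{eq:lac}. The constants $C_0,\dots,C_3$ depend only on $q$.

For $y\ge0$, let $P_y$ be the Poisson operator, which multiplies the $n$th Fourier coefficient by $e^{-|n|y}$. Thus $P_yu(\ze)$ is the harmonic extension of $u$ evaluated at $e^{-y}\ze$, and $P_yP_{y'}=P_{y+y'}$. If $g$ is holomorphic in $\D\setminus\{0\}$, we put $g^y(\ze):=g(e^{-y}\ze)$; for $y=0$, this means the boundary function.

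\begin{lem}\label{lem:ltwo}
{\rm (i)} Every $g\in\NK$ has the form
\begin{equation}\label{eq:form}
g=F+\sum_{j\ge1}a_jz^{-k_j},\qquad F\in H^1,\quad(a_j)\in\ell^2.
\end{equation}
\par{\rm (ii)} There is $C_1\ge1$ such that $P_y|h|\le C_1\|h\|_2$ on $\T$ whenever $h=\sum_{i\ge j}b_iz^{-k_i}\in L^2$ and $k_jy\ge1$.
\end{lem}

\begin{proof}
By Kolmogorov's inequality for conjugate functions, the antianalytic parts of the Fej\'er means of $g$ are bounded in $L^{1/2}$. On polynomials with spectrum in $-\K$, the $L^{1/2}$ and $L^2$ norms are equivalent \cite[Chapter V, \S8]{Z}. This gives (i). In (ii), we have $|k_i-k_l|y\ge(q-1)|i-l|$ for $i,l\ge j$, whence
$$(P_y|h|)^2\le P_y|h|^2\le\sum_{i,l}|b_i||b_l|e^{-(q-1)|i-l|}\le C_1^2\|h\|_2^2$$
for a suitable $C_1$.
\end{proof}

\begin{lem}\label{lem:pole}
If $z^kg\in H^1$ for an integer $k\ge0$, and if $y\ge y'\ge0$ and $\tau>0$, then
$$\log^+(|g^y|/\tau)\le P_{y-y'}\log^+(|g^{y'}|/\tau)+ky.$$
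\end{lem}

\begin{proof}
The function $z^kg^{y'}$ is in $H^1$, so $\log^+(|z^kg^{y'}|/\tau)$ is majorized by the Poisson integral of its boundary values. Evaluate at $e^{-(y-y')}\ze$.
\end{proof}

Given $g$ as in \eqref{eq:form} and $\tau>0$, we write
\begin{equation}\label{eq:tails}
\si_j:=\Big(\sum_{i\ge j}|a_i|^2\Big)^{1/2},\qquad\rho_j:=(\tau^2+\si_j^2)^{1/2}.
\end{equation}
The next lemma is where the linear system appears. The use of the differences $k_l-k_i$, and of the ratios of coefficients to tails, goes back to \cite{DSS}.

\begin{lem}\label{lem:matrix}
There are $C_2,C_3\ge1$ with the following property. Let $g\in\NK$, $\tau>0$, $A\ge1$ and $k_jy\ge C_2A$. If $P_y\log^+(|g|/\tau)\le A$ at some point of $\T$, then
$$\sum_{i\ge j}\frac{|a_i|^2}{\rho_{i+1}^2}\le C_3e^{2A}.$$
\end{lem}

\begin{proof}
Take $C_2=2q/(q-1)$ and $N=\lceil(1-1/q)k_j\rceil$. Then $Ny\ge2A$, and $k_i-k_{i-1}\ge N$ for $i\ge j$ (with $k_0=0$). Let $\ze_0$ be the point in question, and put $z_0=e^{-y}\ze_0$. Consider the normalized Szeg\H{o} kernel
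$$\kappa(z)=\frac{(1-|z_0|^2)^{1/2}}{1-\ov z_0z}$$
and its Taylor polynomial $\ph$ of degree $N-1$. We have $\|\ph\|_2\le1$ and $\|\kappa-\ph\|_2=e^{-Ny}\le e^{-2A}$.

Let $G$ be an outer function with $|G|=\min(1,\tau/|g|)$, so that $|G(z_0)|\ge e^{-A}$. The outer function $\Phi:=G\kappa$ satisfies $\|\Phi\|_2\le1$ and $\|\Phi g\|_2\le\tau$. Put
$$c(n):=\widehat{(\Phi\ov\ph)}(n)=\langle\Phi,z^n\ph\rangle,\qquad d_i:=\langle\Phi g,z^{-k_i}\ph\rangle.$$
Since $\langle\Phi,\kappa\rangle=G(z_0)$, we get $|c(0)|\ge e^{-A}-e^{-2A}\ge e^{-A}/2$. The spectra of $\Phi\ov\ph$ and $F\Phi\ov\ph$ lie in $(-N,\infty)$, and therefore
\begin{equation}\label{eq:system}
c(0)a_i+\sum_{l>i}c(k_l-k_i)a_l=d_i\qquad(i\ge j).
\end{equation}

The functions $z^{-k_i}\ph$, $i\ge j$, have disjoint spectra, so $\sum_{i\ge j}|d_i|^2\le\tau^2$. Next, $|c(k_l-k_i)|^2$ does not exceed the sum of $|\widehat\Phi(n)|^2$ over $k_l-k_i\le n<k_l-k_i+N$. For fixed $l$ and $j\le i<l$, these intervals are disjoint and lie in $[(1-1/q)k_l,k_l)$. The latter intervals have overlap bounded by some $C=C(q)$. Hence the numbers $h_i:=\sum_{l>i}|c(k_l-k_i)|^2$ satisfy $\sum_{i\ge j}h_i\le C$. Finally, \eqref{eq:system} and the Cauchy--Schwarz inequality give
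$$|c(0)|^2|a_i|^2\le\big(|d_i|^2/\tau^2+h_i\big)\rho_{i+1}^2.$$
Dividing by $\rho_{i+1}^2$ and summing, we obtain the lemma with $C_3=4(1+C)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Step 1}

By itself, Lemma \ref{lem:matrix} bounds $\si_j/\tau$ by a double exponential of $A$. In this step we improve the bound to a single exponential.

\begin{prop}\label{prop:local}
There are $\be\in(0,1)$ and $C_0$, depending only on $q$, such that for all $g\in\NK$, $j\ge1$, $\tau>0$ and $y>0$,
\begin{equation}\label{eq:local}
P_y\log^+(|g|/\tau)\ge\be\min\{\log(\si_j/\tau),\,k_jy\}-C_0\quad\text{on }\T.
\end{equation}
\end{prop}

\begin{proof}
Fix an integer $r$ with $q^r\ge80C_2$, and define
\begin{gather*}
A_*=10\log(1+C_1),\qquad M=C_3e^{3A_*},\qquad\Gamma=M+2rC_3+4C_2,\\
S_*=2M+4C_2A_*,\qquad\be=1/(180\Gamma),\qquad C_0=\be S_*.
\end{gather*}
Let $S:=\log(\rho_j/\tau)$. It is enough to prove that
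\begin{equation}\label{eq:goal}
P_y\log^+(|g|/\tau)\ge\be S\qquad\text{when}\quad S_*\le S\le k_jy.
\end{equation}
Indeed, \eqref{eq:local} is trivial if $\min(S,k_jy)<S_*$, and if $S>k_jy\ge S_*$ we may increase $\tau$ until $S=k_jy$.

We write $s_i:=-\log\rho_i$ and $g_i:=F+\sum_{l<i}a_lz^{-k_l}$. The sequence $(s_i)$ is nondecreasing and tends to $s_j+S$.

\smallskip\noindent{\it Splitting into blocks.} Put $j_0=j$. Having defined $j_b$, let $j_{b+1}$ be the least $i\ge j_b+r$ with $s_i-s_{j_b}\ge M$, and stop if there is none. We obtain finitely many blocks $[j_b,j_{b+1})$. Their increments $D_b:=s_{j_{b+1}}-s_{j_b}$ satisfy $\sum D_b\ge S-M\ge S/2$. Define
$$A_b=\max(A_*,D_b/\Gamma),\qquad y_b=\frac{2C_2A_b}{k_{j_b}},\qquad y_b'=\frac{A_b}{10k_{j_{b+1}}}.$$
Then $A_b\le D_b$ and $y_b'\le y_b/2$. Also $A_b\le S/(4C_2)$, so $y_b\le y/2$. We claim that
\begin{equation}\label{eq:block}
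U_b:=P_{y_b-y_b'}\log^+\big(|g_{j_{b+1}}^{y_b'}|/\rho_{j_{b+1}}\big)\ge A_b\quad\text{on }\T.
\end{equation}

Suppose not. We apply Lemma \ref{lem:matrix} to $g_{j_{b+1}}^{y_b'}$, with $\rho_{j_{b+1}}$, $A_b$, $j_b$ and $y_b-y_b'$ in place of $\tau$, $A$, $j$ and $y$. For $l<j_{b+1}$, the passage to the smaller circle multiplies $a_l$ by a factor between $1$ and $e^{A_b/10}$. Thus
$$\sum_{j_b\le l<j_{b+1}}|a_l|^2/\rho_{l+1}^2\le C_3e^{3A_b}.$$
Now $s_{l+1}-s_l=\frac12\log(1+|a_l|^2/\rho_{l+1}^2)$. If $A_b=A_*$, it follows that $D_b\le M/2$, which is false. In any case, each jump $s_{l+1}-s_l$ within the block is at most $\frac12\log(1+C_3e^{3A_b})\le2C_3A_b$. By the minimality of $j_{b+1}$, we get $D_b\le M+2rC_3A_b<\Gamma A_b$, which rules out $A_b=D_b/\Gamma$. This proves \eqref{eq:block}.

\smallskip\noindent{\it Selecting the blocks.} Call $b$ a {\it peak} if $D_c\le2^{|c-b|}D_b$ for all $c$. Given any $c$, an index $b$ that maximizes $2^{-|c-b|}D_b$ is a peak and satisfies $D_c\le2^{-|c-b|}D_b$. So the sum of the $D_b$ over the peaks is at least $S/6$. With each peak we associate the interval
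$$I_b=[s_{j_{b-1}}-A_b,\ s_{j_{b+1}}]\qquad(j_{-1}:=j_0).$$
It contains $[s_{j_b},s_{j_{b+1}}]$ and has length at most $4D_b$. By Vitali's covering lemma, some disjoint subfamily has total length at least $S/18$. We call the corresponding indices {\it selected}. Then
\begin{equation}\label{eq:sum}
\sum_{b\text{ selected}}A_b\ge\frac S{72\Gamma}.
\end{equation}
If $b<c$ are selected, then $I_b$ lies to the left of $I_c$. Hence $c-1>b+1$, and
\begin{equation}\label{eq:sep}
e^{A_c}\rho_{j_{c-1}}\le\rho_{j_{b+1}},\qquad k_{j_{c-1}}y_c\le A_c/10,\qquad y_c\le y_b'.
\end{equation}
The second inequality is due to the choice of $r$. For the third, note that $A_c\le2^{c-b}A_b$, so $y_c/y_b'\le20C_22^{c-b}(80C_2)^{-(c-b-1)}\le1$.

\smallskip\noindent{\it Adding up the contributions.} Fix $\ze_0\in\T$. For $0\le u\le y/2$, put
$$J(i,u,t):=\big(P_{y-u}\log^+(|g_i^u|/t)\big)(\ze_0).$$
This is nonincreasing in $t$. By Lemma \ref{lem:pole},
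\begin{equation}\label{eq:down}
J(i,u',t)\ge J(i,u,t)-k_iu\qquad(u'\le u).
\end{equation}
Since $k_j(y-u)\ge1$, Lemma \ref{lem:ltwo} and the concavity of the logarithm give
\begin{equation}\label{eq:noise}
P_{y-u}\log\big(1+|g_{i'}^u-g_i^u|/\rho_i\big)\le\log(1+C_1e^{k_{i'}u})\le k_{i'}u+A_*/10
\end{equation}
for $j\le i\le i'$. The same quantity bounds $|J(i',u,\rho_i)-J(i,u,\rho_i)|$, because $\big|\log^+|v|-\log^+|v'|\big|\le\log(1+|v-v'|)$. When $u=0$, we may replace $g_{i'}$ by $g$, the bound being $A_*/10$.

Let $E_b:=J(j_{b+1},y_b',\rho_{j_{b+1}})=P_{y-y_b}U_b(\ze_0)$. By \eqref{eq:block}, $E_b\ge A_b$. Now take consecutive selected indices $b<c$, and write $i=j_{c-1}$, $i'=j_{c+1}$. From \eqref{eq:sep}--\eqref{eq:noise} we get
\begin{equation}\label{eq:trans}
\begin{aligned}
J(i,y_c,e^{A_c}\rho_i)&\ge J(i,y_c,\rho_{j_{b+1}})\ge J(j_{b+1},y_c,\rho_{j_{b+1}})-A_c/5\\
&\ge E_b-A_b/10-A_c/5.
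\end{aligned}
\end{equation}
Further, Lemma \ref{lem:pole} applied to $g_i$ shows that
$$U_c\ge\log^+(|g_i^{y_c}|/\rho_i)-A_c/10-\nu,$$
where $\nu:=P_{y_c-y_c'}\log(1+|g_{i'}^{y_c'}-g_i^{y_c'}|/\rho_i)\ge0$. We also know that $U_c\ge A_c$. Since $\max(A,\log^+x)=A+\log^+(e^{-A}x)$, the two bounds combine to give
$$U_c\ge A_c+\log^+\big(|g_i^{y_c}|/(e^{A_c}\rho_i)\big)-A_c/10-\nu.$$
Apply $P_{y-y_c}$ to this inequality. We have $P_{y-y_c}\nu\le A_c/5$ by \eqref{eq:noise}, so \eqref{eq:trans} yields
$$E_c-A_c/10\ge E_b-A_b/10+2A_c/5.$$

For the first selected index, $E_b-A_b/10\ge2A_b/5+A_*/10$. For the last one, \eqref{eq:down} and \eqref{eq:noise} with $u=0$ give
$$\big(P_y\log^+(|g|/\tau)\big)(\ze_0)\ge E_b-A_b/10-A_*/10.$$
The left-hand side is therefore at least $2/5$ times the sum in \eqref{eq:sum}, and \eqref{eq:goal} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Step 2}

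Let $f=F+\sum a_jz^{-k_j}$ be a non-null function in $\NK$. We are going to show that
\begin{equation}\label{eq:weak}
m\{|f|\le e^{-t}\}\le Ct^{-\al_0}\qquad(t\ge1),
\end{equation}
with $\al_0\in(0,1)$ depending only on $q$. The theorem then holds with $\al=\al_0/2$. In this section, $C$ stands for various constants that depend on $f$ and $\K$, but not on $t$.

We may assume that infinitely many $a_j$ are nonzero, since otherwise \eqref{eq:log} applies. Normalize $f$ so that $\si_1=e^{-2}$, and write $\si_j=e^{-2t_j}$. Then $1=t_1\le t_2\le\dots$ and $t_j\to\infty$. In the spirit of Beurling (see \cite[Chapter VII]{K}), we approximate $f$ by functions holomorphic in thin annuli. For $t\ge1$, put
$$f_t:=F+\sum_{j:\,t_j\le t}a_jz^{-k_j},\qquad Y(t):=\min_{j:\,t_j\le t}\frac{t_j}{k_j}.$$
The function $Y$ is nonincreasing. If $t_j\le T$ and $y\le Y(T)$, then
$$|a_j|^2e^{2k_jy}\le|a_j|^2/\si_j\le2(\si_j-\si_{j+1}).$$
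Consequently,
\begin{equation}\label{eq:approx}
\|f_T^y\|_1\le C,\quad\|f_T^y-f_t^y\|_2\le2e^{-t}\qquad(1\le t\le T,\ 0\le y\le Y(T)).
\end{equation}
If $t_j\le T-1$, the $j$th tail of $f_T^y$, in the sense of \eqref{eq:tails}, is at least $\si_j/2$. Proposition \ref{prop:local} therefore gives
\begin{equation}\label{eq:lower}
P_d\log^+(e^{3s}|f_T^y|)\ge\be s-C\qquad(t_j\le T-1,\ s\ge t_j,\ d\ge s/k_j).
\end{equation}

Set $\eps=\be/6$, and define
$$\chi_t(v):=\min\Big\{1,\frac1t\log^+\frac1{|v|}\Big\},\qquad p(t):=\sup_{0\le y\le\eps Y(t)}\int\chi_t(f_t^y).$$
Our aim is to prove that $p$ decays like a power. Below, $X$ denotes a measurable function with $0\le X\le1$. The letter $R$ denotes a function with $R\ge1$ and $\int R\le C$, which may change from one occurrence to the next. We record four facts, valid for $1\le t\le T$.

\smallskip
(F1) If $y\le Y(T)$, then $|f_T^y|\le Re^{-TX}$ with $X=\chi_T(f_T^y)$. Indeed, one can take $R=1+|f_T^y|$.

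(F2) If $y\le Y(T)$ and $|f_T^y|\le Re^{-tX}$, then $|f_t^y|\le Re^{-tX}$. To see this, add $e^t|f_T^y-f_t^y|$ to $R$ and use \eqref{eq:approx}.

(F3) If $y\le\eps Y(t)$ and $|f_t^y|\le Re^{-tX}$, then $\int X\le p(t)+C/t$. This holds because $X\le\chi_t(f_t^y)+t^{-1}\log R$.

(F4) Let $y$ lie strictly between two numbers $y',y''\in[0,Y(t)]$, and suppose $|f_t^{y'}|\le Re^{-tX}$. Consider the bounded harmonic function in the corresponding annulus with boundary data $X$ on $|z|=e^{-y'}$ and $0$ on $|z|=e^{-y''}$. Let $V(\ze)$ be its value at $e^{-y}\ze$. Then
$$|f_t^y|\le Re^{-tV},\qquad\int V=\frac{y''-y}{y''-y'}\int X.$$
The inequality follows from the subharmonicity of $\log|f_t|$ and the concavity of the logarithm. The new $R$ is the harmonic extension of the data given by the old $R$ and by $1+|f_t^{y''}|$. The identity holds because circular means of harmonic functions are affine in $y$.

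\smallskip
It follows from (F1)--(F3) that
\begin{equation}\label{eq:mono}
p(T)\le p(t)+C/t\qquad(T\ge t).
\end{equation}
We now fix the constants
$$B=4/\be,\qquad\Lambda=4\pi B/\eps^2,\qquad\de=1/(2\Lambda),\qquad L=48e^{2\Lambda},$$
which depend only on $q$. Given $t\ge2$, we distinguish two cases.

\smallskip\noindent{\it Case 1: $Y(Lt)\le\eps Y(t)/2$.} Let $T=3Lt$, take any $y'\in[0,\eps Y(T)]$, and put $X=\chi_T(f_T^{y'})$. Choose $j$ with $t_j\le Lt$ and $t_j/k_j=Y(Lt)$. Since $Y(Lt)<Y(t)$, the number $s:=t_j$ exceeds $t$. Put $y=\eps Y(t)$. Then $y-y'\ge Y(Lt)=s/k_j$. As $3s\le T$, (F1) gives
$$\log^+(e^{3s}|f_T^{y'}|)\le\log R+3s(1-X),$$
and comparison with \eqref{eq:lower} shows that
\begin{equation}\label{eq:gap}
P_{y-y'}X\le1-\be/3+(C+P_{y-y'}\log R)/t.
\end{equation}

Next, apply (F2) and then (F4) with $y''=Y(t)$. We obtain $|f_t^y|\le Re^{-tV}$, where $\int V\ge(1-\eps)\int X$. The maximum principle gives $V\le P_{y-y'}X$. By \eqref{eq:gap}, the function $X_1:=\min\{1,V/(1-\be/3)\}$ satisfies
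$$\int X_1\ge\theta^{-1}\int X-C/t,\qquad\theta:=\frac{1-\be/3}{1-\be/6}<1.$$
Since $X_1\le2V$, we have $|f_t^y|\le Re^{-tX_1/2}$. Then (F2) and (F3) give $\int X_1\le p(t/2)+C/t$. Taking the supremum over $y'$, we conclude that
\begin{equation}\label{eq:caseone}
p(3Lt)\le\theta\,p(t/2)+C/t.
\end{equation}

\smallskip\noindent{\it Case 2: $Y(Lt)>\eps Y(t)/2$.} This time let $T=Lt$. Take any $y'\in[0,\eps Y(T)]$, and put $X=\chi_T(f_T^{y'})$ and $h=\eps Y(T)/2$. One of the points $y'\pm h$ lies in $[0,\eps Y(T)]$; call it $y''$, and let $y=(y'+y'')/2$. By (F1) and (F4),
$$|f_T^y|\le Re^{-TV},\qquad\int V=\frac12\int X.$$
Regard $X$ and $V$ as $2\pi$-periodic functions of the angle $x$. The Poisson formula for a strip says that $V$ is the convolution of $X$ with $(2h\cosh(\pi x/h))^{-1}$ on the real line. Hence
\begin{equation}\label{eq:harnack}
V(x)\ge e^{-\pi|x-x_0|/h}V(x_0)\quad\text{for all }x,x_0.
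\end{equation}

We shall show that $V\le1/8$ outside a small set. Choose $j$ with $t_j\le t$ and $t_j/k_j=Y(t)$, and put $s=t_j+\de\log t$ and $d=s/k_j$. Since $h>\eps^2Y(t)/4$, we have $\pi Bd/h\le\Lambda s/t_j$. Suppose $V(x_0)>1/8$. Then \eqref{eq:harnack} gives
$$TV(x)\ge6t\,e^{2\Lambda-\Lambda s/t_j}\ge3s\qquad(|x-x_0|\le Bd).$$
To check the last inequality, note that $s\le2t_j\le2t$ if $t_j\ge\de\log t$. Otherwise $s\le\log t\le2\sqrt t$, while $\Lambda s/t_j\le\Lambda+\frac12\log t$.

Thus $\log^+(e^{3s}|f_T^y|)$ is at most $\log R$ for $|x-x_0|\le Bd$, and at most $\log R+3s$ elsewhere. The operator $P_d$ is convolution with $d/(\pi(x^2+d^2))$, and this kernel has mass at most $2/(\pi B)\le\be/6$ outside $[-Bd,Bd]$. So \eqref{eq:lower} yields
$$\be s-C\le\log P_dR(x_0)+\be s/2.$$
Consequently, $P_dR(x_0)\ge t^{\be\de/2}/C$. By Chebyshev's inequality, $m\{V>1/8\}\le Ct^{-\be\de/2}$.

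The function $X_1:=\min(1,8V)$ therefore satisfies $\int X_1\ge4\int X-Ct^{-\be\de/2}$. Since $TV\ge tX_1$, (F2) and (F3) give $\int X_1\le p(t)+C/t$. It follows that
\begin{equation}\label{eq:casetwo}
p(Lt)\le p(t)/4+Ct^{-\be\de/2}.
\end{equation}

\smallskip
Combining \eqref{eq:caseone}, \eqref{eq:casetwo} and \eqref{eq:mono}, we find that
$$p(3Lt)\le\theta\,p(t/2)+Ct^{-\be\de/2}\quad\text{for all }t\ge2.$$
Choose $0<\al_0<\be\de/2$ with $(6L)^{\al_0}\theta<1$. Since $p\le1$, iteration gives $p(t)\le Ct^{-\al_0}$. Finally, let $X$ be the indicator of $\{|f|\le e^{-t}\}$. Then $|f_t|\le Re^{-tX}$ on $\T$, with $R=1+|f|+e^t|f-f_t|$. An application of (F3) with $y=0$ proves \eqref{eq:weak}, and with it the theorem.

\section{Proof of Theorem \ref{thm:neg}}

Now $\K$ is an arbitrary infinite set. We construct $f$ by successive corrections. Each one is first made with the help of an independent variable and then transferred to $\T$, a familiar device in the theory of Hardy martingales (for these, see \cite{Gar}). We write $m_2=m\times m$.

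\begin{lem}\label{lem:transfer}
Let $u$ be a trigonometric polynomial, $a\in\C$, and $A\subset\T$ a measurable set. Let $H\in L^\infty(\T^2)$ be such that $H(\ze,\cdot)\in zH^\infty$ for all $\ze$, and $H(\ze,\cdot)=0$ for $\ze\notin A$. Put
$$u^*(\ze,z)=u(\ze)+a\ov z+H(\ze,z),$$
and suppose $|u^*|<r$ on a measurable set $A^*\subset A\times\T$. Given $\eta>0$ and a real Lipschitz function $\Psi$ on $\C$, there are $k\in\K$, a polynomial $h$ with $h(0)=0$, and a set $A'\subset A$ such that $u':=u+a\ze^{-k}+h$ has the following properties.
\par{\rm (i)} The spectra of $u$ and $u'-u$ are disjoint, $\|h\|_2\le\|H\|_2+\eta$, and $\|h\|_{L^2(\T\setminus A)}\le\eta$.
\par{\rm (ii)} $|u'|<r$ on $A'$, $|m(A')-m_2(A^*)|\le\eta$, and
$$\int_{A'}\Psi(u')\ge\int_{A^*}\Psi(u^*)\,dm_2-\eta.$$
\end{lem}

\begin{proof}
Approximate $H$ in $L^2(\T^2)$ by a trigonometric polynomial $H_1$ that involves only positive powers of $z$. The open set $\{|u+a\ov z+H_1|<r\}$ then contains all of $A^*$ except for a part of small measure. So it contains a finite union $\Omega$ of rectangles whose symmetric difference with $A^*$ is small. Put
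$$h(\ze)=H_1(\ze,\ze^k),\qquad A'=\{\ze\in A:\,(\ze,\ze^k)\in\Omega\}.$$
For large $k\in\K$, the requirements on the spectra are met. For every measurable $E\subset\T$ and every Riemann integrable $\Theta$ on $\T^2$, we have
$$\int_E\Theta(\ze,\ze^k)\,dm(\ze)\to\int_{E\times\T}\Theta\,dm_2\qquad(k\to\infty).$$
For trigonometric polynomials this is the Riemann--Lebesgue lemma, and the general case follows by approximation from above and below. The remaining assertions therefore hold once the two approximations are good enough and $k$ is large.
\end{proof}

Define
$$\ell_0=100,\qquad B_n=\sqrt{\ell_n},\qquad\eps_n=\frac1{2B_n},\qquad\ell_{n+1}=\ell_n+\log(1+\eps_n^2).$$
Since $\ell_{n+1}-\ell_n\ge1/(5\ell_n)$, we have $\ell_n\to\infty$, and an interval $[\ell,\ell+1]$ contains $O(\ell)$ terms of the sequence. We also put
$$\phi(w)=\tfrac12\log(1+|w|^2),\qquad\Psi_n(v)=\ell_n-\phi(e^{\ell_n}v).$$
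The function $\Psi_n$ is Lipschitz, and $0<\Psi_n(v)\le\ell_n$ for $|v|\le3B_ne^{-\ell_n}$.

We shall construct trigonometric polynomials $u_n$ and decreasing sets $A_n$ such that
\begin{equation}\label{eq:state}
|u_n|<B_ne^{-\ell_n}\ \text{ on }A_n,\qquad Q_n:=\int_{A_n}\Psi_n(u_n)\ge\sqrt{\ell_n}.
\end{equation}
We begin with $u_0=0$ and $A_0=\T$, so that $Q_0/\sqrt{\ell_0}=10$. The passage from $n$ to $n+1$ consists of two moves. In describing them, we drop the subscript $n$ from $\ell_n$, $B_n$, $\eps_n$ and write $\ell'=\ell_{n+1}$.

\smallskip\noindent{\it First move.} This is a spherical counterpart of the Frostman shift. The same recursion underlies the $SU(2)$ nonlinear Fourier transform (see \cite{AMT}). For $\ze\in A_n$, put $w=e^\ell u_n(\ze)$, so that $|\eps w|<1/2$, and let
$$w^*=\frac{w+\eps\ov z}{1-\eps zw}=\eps\ov z+\frac{(1+\eps^2)w}{1-\eps zw},\qquad u^*=e^{-\ell'}w^*.$$
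Then $u^*=u_n+a\ov z+H$, where $a=\eps e^{-\ell'}$ and $H=\eps zwu_n/(1-\eps zw)$. For $\ze\notin A_n$, we define $u^*$ by the same formula with $H=0$. Note that $|H|\le Be^{-\ell}$, and that $|u^*|<3Be^{-\ell'}$ on $A^*:=A_n\times\T$. The identity
$$1+|w^*|^2=\frac{(1+\eps^2)(1+|w|^2)}{|1-\eps zw|^2}$$
shows that the mean of $\phi(w^*)$ in $z$ equals $\phi(w)+(\ell'-\ell)/2$. Since $m(A_n)\ge Q_n/\ell$, we get
$$\int_{A^*}\Psi_{n+1}(u^*)\,dm_2=Q_n+\frac{\ell'-\ell}2\,m(A_n)\ge Q_n\Big(1+\frac{\ell'-\ell}{2\ell}\Big)>Q_n\sqrt{\ell'/\ell}.$$
Lemma \ref{lem:transfer}, with a sufficiently small $\eta\le e^{-\ell}$, provides $u'$ and $A'\subset A_n$ such that
\begin{equation}\label{eq:half}
|u'|<3Be^{-\ell'}\ \text{ on }A',\qquad\int_{A'}\Psi_{n+1}(u')>Q_n\sqrt{\ell'/\ell}.
\end{equation}

\smallskip\noindent{\it Second move.} We now remove the factor $3$ by an analytic correction. For $\ze\in A'$, put $w=e^{\ell'}u'(\ze)$. If $|w|\le B$, let $W(z)\equiv w$. Otherwise, set
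$$D=(\ell'-\log B)(1+B^{-2}),\qquad\vartheta=D^{-1}\log(|w|/B)\in(0,1).$$
Let $W$ be the outer function with $W(0)=w$ whose modulus is $Be^D$ on the arc $\{e^{2\pi ix}:0<x<\vartheta\}$ and $B$ elsewhere. Observe that $e^{-\ell'}|W|\le e^{\ell'/B^2}\le e^2$.

Put $u^*=e^{-\ell'}W$ for $\ze\in A'$, and $u^*=u'$ for the other $\ze$. Let $A^*$ be the part of $A'\times\T$ where $|W|\le B$. We have $\phi(B)\ge\log B$, and the derivative of $\phi$ with respect to $\log|w|$ is at least $(1+B^{-2})^{-1}$ for $|w|\ge B$. Hence, when $|w|>B$,
$$(1-\vartheta)(\ell'-\phi(B))\ge\ell'-\phi(B)-\frac{\log(|w|/B)}{1+B^{-2}}\ge\ell'-\phi(w).$$
This means that $\int_{A^*}\Psi_{n+1}(u^*)\,dm_2\ge\int_{A'}\Psi_{n+1}(u')$. We apply Lemma \ref{lem:transfer} with $a=0$, $r=B_{n+1}e^{-\ell'}$ and a small $\eta\le e^{-\ell}$. In view of \eqref{eq:half}, it yields $u_{n+1}$ and $A_{n+1}\subset A'$ that satisfy the first condition in \eqref{eq:state} and
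$$Q_{n+1}/\sqrt{\ell_{n+1}}\ge Q_n/\sqrt{\ell_n}.$$

The correction $u^*-u'$ is at most $4Be^{-\ell}$ in modulus on $A^*$. On the rest of $A'\times\T$, a set of measure at most $m(A')-m(A_{n+1})+\eta$, it is bounded by an absolute constant. Taking both moves into account, we obtain
\begin{equation}\label{eq:incr}
\|u_{n+1}-u_n\|_2^2\le C\big(e^{-\ell_n}+m(A_n)-m(A_{n+1})\big)
\end{equation}
with an absolute $C$, and also
\begin{equation}\label{eq:outside}
\|u_{n+1}-u_n\|_{L^2(\T\setminus A_n)}\le3e^{-\ell_n}.
\end{equation}

\smallskip\noindent{\it Setting aside small sets.} Fix a sequence $n_1<n_2<\dots$ that grows so fast that the numbers $\lambda_i:=\ell_{n_i}$ satisfy $\lambda_i\ge4^i$ and $\psi(\lambda_i/2)\ge4^i\sqrt{\lambda_i}$. At the time $n=n_i$, before making the two moves, we delete from $A_n$ a subset $E_i$ that carries the fraction $2^{-i-1}$ of the integral $Q_n$. Since $\prod(1-2^{-i-1})\ge1/2$, the ratio $Q_n/\sqrt{\ell_n}$ never drops below $5$, and \eqref{eq:state} holds throughout. Because $\Psi_n\le\ell_n$, we have
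$$m(E_i)\ge2^{-i-1}\lambda_i^{-1/2}.$$

The increments $u_{n+1}-u_n$ have disjoint spectra. By \eqref{eq:incr}, the $u_n$ converge in $L^2$ to a function $f\in\NK$ with $\widehat f(0)=0$. It is non-null, because the coefficient $a$ introduced in the very first move is never changed. From \eqref{eq:state} and \eqref{eq:outside} we get $\|f\|_{L^2(E_i)}=O(\lambda_ie^{-\lambda_i})$. The part of $E_i$ where $|f|>e^{-\lambda_i/2}$ thus has measure $O(\lambda_i^2e^{-\lambda_i})$, which is less than $m(E_i)/2$ for large $i$. For such $i$,
$$\int\psi\Big(\log^+\frac1{|f|}\Big)\ge\frac{m(E_i)}2\,\psi(\lambda_i/2)\ge2^{i-2}.$$
Letting $i\to\infty$ completes the proof.

\section{Proofs of Theorems \ref{thm:szego} and \ref{thm:ext}}

\begin{proof}[Proof of Theorem \ref{thm:szego}]
Suppose $h$ is a nonzero element of $L^2(w)$ orthogonal to $\mathcal E_\K$. Then $f:=\ov hw$ is a non-null function in $\NK$, and
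$$\log^+(1/w)\le2\log^+(1/|f|)+\log^+(|h|^2w).$$
The last term is integrable. So (b) follows from Theorem \ref{thm:main}. If $\K$ is finite, then $f$ satisfies \eqref{eq:log}, and the same inequality shows that \eqref{eq:szego} fails. This is one half of (a).

If $\K$ is infinite, take $f$ from Theorem \ref{thm:neg} with $\psi(t)=t$, and let $w=|f|$. This weight satisfies \eqref{eq:szego}. The function $\ov f/|f|$, taken to be $0$ where $f=0$, is a nonzero element of $L^2(w)$ orthogonal to $\mathcal E_\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
If \eqref{eq:dlr} holds, then $f$ is already extreme in the unit ball of $H^\infty$. Suppose now that $w:=1-|f|$ has an integrable logarithm. Let $\mathcal P$ be the linear span of the $z^n$ with $n\ge1$ or $-n\in\K$. We claim that $1$ is not in the closure of $\mathcal P$ in $L^1(w)$.

Otherwise there are $p_\nu\in\mathcal P$ such that the functions $g_\nu:=\ov z(1-p_\nu)$ tend to $0$ in $L^1(w)$, and hence in measure. For each $\tau>0$, we then have
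$$\int\log^+\frac{|g_\nu|}\tau\le\frac1\tau\int|g_\nu|w+\int_{\{|g_\nu|>\tau\}}\log\frac1w\longrightarrow0.$$
On the other hand, $g_\nu\in\mathcal N_{\K'}$ for a fixed infinite lacunary set $\K'$ containing $\{1\}\cup(\K+1)$, and $\widehat g_\nu(-1)=1$. Apply Proposition \ref{prop:local} to $\K'$, with $j=1$ and $y$ large, and integrate over $\T$. This gives
$$\int\log^+(|g_\nu|/\tau)\ge\be\log(1/\tau)-C_0,$$
which is a contradiction when $\tau$ is small.

By the Hahn--Banach theorem, there is a function $h$ with $|h|\le w$, $\int h\ne0$, and $\int hp=0$ for all $p\in\mathcal P$. The last condition says that $h\in H^\infty_\K$. Since $\|f\pm h\|_\infty\le1$, the function $f$ is not an extreme point.
\end{proof}

\end{document}
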